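\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\begin{document}
\title{Loss of confinement and prevalence of oscillatory motions for a charged particle in the field of a non-stationary current}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule
\begin{abstract}
A constant current along an infinite straight wire keeps every charged particle with non-zero angular momentum between two cylinders. We prove that, for a relativistic particle, any real-analytic periodic modulation of the current, however small, destroys this confinement for most initial conditions. For all values of the momenta with non-zero angular momentum, the proportion of initial conditions of energy at most $N$ whose motion is oscillatory tends to one as $N\to\infty$. These motions are recurrent, reach arbitrarily large energies, and go arbitrarily far from the wire and arbitrarily close to it. In particular, oscillatory motions have infinite Lebesgue measure in this smooth Hamiltonian system. No assumption is made on the dynamics at low energy, to which the orbits keep returning.
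\end{abstract}
\hrule

\section{Introduction}
A particle of unit mass and charge in the field of a vector potential $A$ obeys, when the speed of light is $1$, the Lorentz force equation
\begin{equation}\label{lor}
\frac{d}{dt}\frac{\dot q}{\sqrt{1-|\dot q|^2}}=-\partial_tA+\dot q\times(\nabla\times A).
\end{equation}
We take as source a neutral infinite straight wire carrying a periodic current.

For a constant current the problem is integrable, and particles with non-zero angular momentum stay between two cylinders around the wire \cite{ALP,GP}. Garz\'on and Mar\`o \cite{GM} derived the field of a periodic current. For small modulations, and in the Newtonian approximation, they found stable radially periodic motions surrounded by subharmonic and quasiperiodic ones. Radially periodic solutions of \eqref{lor} were then obtained by Garz\'on and Torres \cite{GT}. Xie, Xu and Zheng \cite{XXZ} studied resonances by Melnikov's method, and suggested that the resonant orbits confine the motion globally. These works describe particular solutions, and leave open whether a typical particle remains confined.

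We show that it does not. For every non-constant real-analytic current, the confined motions fill a vanishing proportion of the phase space at high energy. Almost all the other motions are oscillatory, that is, unbounded but recurrent.

Oscillatory motions are usually constructed by symbolic dynamics, which gives null sets, and their measure is hard to determine. For the three-body problem see \cite{GK} and the references there. For smooth models of Fermi acceleration with strong twist, there are results on the measure and dimension of escaping orbits and on elliptic islands \cite{Dol,DS1,DS2}. For piecewise smooth Fermi--Ulam models, De Simoi and Dolgopyat \cite{DD1} showed that oscillatory orbits have full dimension, and described positive measure as expected but out of reach. They later obtained full measure for dispersing models, which are hyperbolic at all energies \cite{DD2}. We know of no earlier proof of positive measure for a smooth model of this kind. The difficulty is that the orbits return to low energies, where KAM curves may be present and where the hyperbolicity acquired at high energy may be cancelled.

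Our proof has three parts. First, each passage near the wire changes the energy by an amount of order one, given by the Hilbert transform of the current, while the time between passages is exponential in the energy. The energy therefore behaves like a random walk. Second, $B$ visits to low energies can cancel at most about $B^{2.81}$ of the logarithmic growth of a tangent vector, outside a very small set. Third, a walk that climbs to height $N$ typically makes about $N$ such visits and gains about $N^3$ in logarithmic growth. So it forgets its past, and this forces every invariant set to have an asymptotic density.

The second part is related to the recent proof of positive metric entropy for the standard map with large parameter by OpenAI \cite{OAI}, made effective by Slijep\v{c}evi\'c \cite{Sl}. Comparing the two sides of a cancellation at matched scales, by means of a telescoping sum, is the idea of the cancellation estimate in \cite{OAI}, and we use it. Those theorems do not apply here, and we do not rely on them. We have no large parameter, the kick is an arbitrary analytic function, and the middle of a cancellation can be any piece of orbit. We deal with this through a minimal counterexample and an obstruction involving several consecutive kicks. The use of expanding curves and martingales follows Dolgopyat's method \cite{Dol,DS2}.

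Section \ref{s2} contains the statements and Section \ref{s3} the estimates on the potential. In Section \ref{s4} the flow is reduced to a twist map. The theorems are proved in Section \ref{s5}.

\section{Statement of the main results}\label{s2}
Let the wire be the $z$-axis, and let the current be $I_0+I(t)$, where $I_0\ne0$ and $I$ is $T$-periodic with zero mean. We write $\TT=\RR/T\mathbb Z$, and $\langle\cdot\rangle$ for the mean over $\TT$. In cylindrical coordinates, with $\mu_0=2\pi$, the retarded potential is
\begin{equation}\label{pot}
A=\big(a(t,r)-I_0\ln r\big)\hat z,\qquad a(t,r)=\int_0^\infty\frac{I(t-\sqrt{r^2+s^2})}{\sqrt{r^2+s^2}}\,ds .
\end{equation}
In \cite{GM,GT} the term $a$ has the opposite sign. This amounts to replacing $I$ by $-I$ and does not affect our statements.

The angular momentum $L$ and the canonical momentum $p_z$ are first integrals of \eqref{lor}. Once they are fixed, the radial motion has the Hamiltonian \cite{GT}
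\begin{equation}\label{ham}
H=\sqrt{p_r^2+m^2},\qquad m^2=1+\frac{L^2}{r^2}+P^2,\qquad P=p_z+I_0\ln r-a(t,r),
\end{equation}
whose value is the energy of the particle.

\begin{Def}
A solution is \emph{confined} if $H$ is bounded along it. It is \emph{oscillatory} if, both as $t\to+\infty$ and as $t\to-\infty$,
\[
\liminf H<\infty=\limsup H,\qquad \liminf r=0,\qquad\limsup r=\infty .
\]
\end{Def}

\begin{The}\label{A}
Let $I\not\equiv0$ be real-analytic, and let $I_0\neq0$, $L\ne0$ and $p_z\in\RR$. Then almost every solution of \eqref{ham} is either confined or oscillatory. Moreover, there is $C$ such that for all large $N$
\[
\frac{\operatorname{area}\{(r,p_r):H(0,r,p_r)\le N,\ \text{the solution is not oscillatory}\}}{\operatorname{area}\{(r,p_r):H(0,r,p_r)\le N\}}\le CN^{-1/1600}.
\]
\end{The}

\begin{Rem}\rm
By Fubini's theorem, the oscillatory solutions of \eqref{lor} have infinite Lebesgue measure in the six-dimensional phase space. There is no condition on the amplitude or the frequency of $I$, so the theorem covers $I=\varepsilon\cos\omega t$ for all $\varepsilon,\omega\ne0$. We work with \eqref{lor} because an unconfined particle necessarily leaves the range of validity of the Newtonian approximation.
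\end{Rem}

Theorem \ref{A} follows from a result on maps. Let $\Sigma$ be the disjoint union of a compact planar domain $\Sigma_0$ and a half cylinder $\TT\times[\underline E,\infty)$ with coordinates $(x,E)$. Let $\mu$ be the area on $\Sigma$, and put $E=0$ on $\Sigma_0$.

\begin{Def}\label{def2}
An area-preserving bijection (mod $0$) $F$ of $\Sigma$, with $E\circ F-E$ bounded, is a \emph{kicked twist map} of order $k$, with kick $f$ and rate $c_0>0$, if the following hold.
\begin{itemize}
\item[(i)] For large $E$ one has $F=\mathcal T\circ S$, where $\mathcal T(x,E)=(x+\tau(E),E)$ and $S(x,E)=(x+\alpha(x,E),E+\kappa(x,E))$ is exact symplectic.
\item[(ii)] As $E\to\infty$, $\kappa(\cdot,E)\to f$ in $\mathcal C^k$, and for $i+j\le k$
\[
\partial_x^i\partial_E^j\kappa=O(E^{-3j/4}),\qquad\partial_x^i\partial_E^j\alpha=O(E^{-3(j+1)/4}).
\]
\item[(iii)] $\tau'>0$, $\tau''/\tau'\to c_0$, and $\tau^{(j)}=O(\tau')$ for $1\le j\le k$.
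\item[(iv)] Outside a finite union $\mathcal Z\supset\partial\Sigma$ of compact smooth arcs, $F^{\pm1}$ are smooth and preserve orientation. Their derivatives up to order $k$ are bounded on bounded sets.
\end{itemize}
\end{Def}

\begin{The}\label{B}
Given a non-constant real-analytic $f:\TT\to\RR$ and $c_0>0$, there is $k$ with the following property. Every kicked twist map of order $k$ with kick $f$ and rate $c_0$ has no wandering set of positive measure, and the set $\mathcal B$ of its bounded orbits satisfies
\[
\mu(\mathcal B\cap\{|E-N|\le1\})\le CN^{-1/1600}.
\]
\end{The}

\section{The electromagnetic potential}\label{s3}
Write $I=\sum_{n\ne0}\hat I_ne^{i\omega_nt}$ with $\omega_n=2\pi n/T$, and set
\begin{equation}\label{kick}
\phi(t)=\sum_{n\neq0}\sqrt{\frac{\pi}{i\omega_n}}\,\hat I_ne^{i\omega_nt},\qquad f(t)=-i\pi\sum_{n\ne0}\operatorname{sgn}(n)\hat I_ne^{i\omega_nt}.
\end{equation}
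Thus $f$ is $\pi$ times the Hilbert transform of $I$. It is real-analytic and not constant.

\begin{Pro}\label{P1}
For all $i,j\ge0$,
\begin{align*}
\partial_t^i(r\partial_r)^ja(t,r)&=O(1+|\ln r|)&&(r\le2),\\
\partial_u^i(r\partial_r)^j\big[a(u+r,r)-(2r)^{-1/2}\phi(u)\big]&=O(r^{-3/2})&&(r\ge1).
\end{align*}
Moreover $f(t)=-\int_0^\infty\phi'(t+s)s^{-1/2}ds$.
\end{Pro}
\begin{proof}
The substitution $s=r\sinh\xi$ in \eqref{pot} gives $a=\sum\hat I_ne^{i\omega_nt}K_0(i\omega_nr)$. The Bessel function $K_0$ has a logarithmic singularity at $0$. At infinity $e^\zeta K_0(\zeta)=\sqrt{\pi/2\zeta}\,(1+O(1/\zeta))$, and this expansion can be differentiated. Since $\hat I_n$ decays exponentially, both estimates follow. The last formula follows from $\int_0^\infty e^{i\omega s}s^{-1/2}ds=\sqrt{\pi/(-i\omega)}$.
\end{proof}

\section{Hamiltonian formulation and reduction}\label{s4}
Reflecting the $z$-axis, we may assume $I_0>0$. Since $r\ge|L|/H$, we have $|\dot H|\le|\partial_ta|\le C(1+\ln H)$. Hence all solutions are global and avoid the wire.

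\begin{Pro}\label{P2}
For every $k$, the flow of \eqref{ham} on $\TT\times\RR^+\times\RR$ has a global section $\Sigma$ whose return map $F$ is a kicked twist map of order $k$. Its kick is the function $f$ in \eqref{kick}, its rate is $1/I_0$, and $\mu$ is the flux of $dt\,dr\,dp_r$. Moreover $\tau(E)\asymp\sqrt E\,e^{E/I_0}$.

Between $z$ and $F(z)$ one has $H=E(z)+O(1)$, and the flight time is bounded on bounded sets. For large $E=E(z)$ the flight time is $\asymp\tau(E)$, while $\min r\asymp1/E$ and $\max r\asymp e^{E/I_0}$.
\end{Pro}
\begin{proof}
Orbits are the characteristics of $E\,dt-p_r\,dr$ on $\{E=H\}$. Consider a pericentre, meaning a point with $p_r=0$ and $r<1$, with time $t_*$ and large energy $E_*\in[N/2,2N]$. We follow its orbit forwards (upper signs) and backwards (lower signs). The symbol $O_k$ denotes a bound that also holds after applying $\partial_t^i(E\partial_E)^j$, $i+j\le k+3$, in the time and energy variables in use. We fix a small $\delta>0$. The constants $C$ in the exponents depend on $k$ but not on $\delta$.

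\emph{Step 1: the zone $r\le1$.} Put $\xi=rp_r$. Solving $r^2(E^2-1-P^2)=\xi^2+L^2$ with the help of Proposition \ref{P1} gives
\[
\ln r=\tfrac12\ln(\xi^2+L^2)-\ln E+O_k(N^{-2}\ln^2N).
\]
With $\xi$ as time, the equations are $dt/d\xi=-\partial_E\ln r$ and $dE/d\xi=\partial_t\ln r$. At $r=1$ we have $\xi=\pm E+O_k(N^{-1}\ln^2N)$. Hence, there,
\[
(t\mp1,E)=(t_*,E_*)+O_k(N^{-1+\delta}).
\]

\emph{Step 2: the zone $1\le r\le r_N:=N^{2+\delta}$.} With $p=\sqrt{E^2-m^2}$,
\[
\frac{d(t\mp r)}{dr}=\pm\Big(\frac Ep-1\Big),\qquad\frac{dE}{dr}=\mp\frac{P\,\partial_ta}{p}.
\]
Let $p_0,P_0$ be the values of $p,P$ for $a=0$, and let $\Theta(r,E)=\int_1^r(E/p_0-1)$. Then $\Theta=O_k(N^{2\delta})$. In the variables $(t\mp r\mp\Theta,\,E/N)$ the vector field and its derivatives are $O(N^{-2+C\delta}r^{-1/2})$. The integral of this bound is $O(N^{-1+C\delta})$, so the flow is that close to the identity, with derivatives. Putting $\Theta_+=\Theta$ and $\Theta_-=-2r-\Theta$, we obtain $t-r=t_*+\Theta_\pm(r,E_*)+O_k(N^{-1+C\delta})$ and
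\begin{equation}\label{near}
E(r)=E_*\mp\int_1^r\frac{P_0(\rho)}{E_*\sqrt{2\rho}}\,\phi'\big(t_*+\Theta_\pm(\rho,E_*)\big)\,d\rho+O_k(N^{-1+C\delta}).
\end{equation}
In particular $E(r_N)-E_*=O_k(N^{C\delta})$.

For the lower sign, the integral and its $t_*$-derivatives are $O(1/N)$, by an integration by parts. For the upper sign, take $s=\Theta$ as the variable of integration. For large $\rho$ we have $\partial_\rho\Theta\sim P_0^2/2E_*^2$ and $\Theta\sim\rho P_0^2/2E_*^2$. A bounded range of $\rho$ contributes $O(1/N)$. The rest is $\int b_N(s)\phi'(t_*+s)\,ds$, where $b_N$ is decreasing, $b_N(s)\le Cs^{-1/2}$, and $b_N(s)\to s^{-1/2}$ as $N\to\infty$. The second mean value theorem controls the tails, and $\Theta(r_N,E_*)\to\infty$. So the integrals in \eqref{near} are bounded. By Proposition \ref{P1}, $E(r_N)-E_*$ tends in $\mathcal C^{k+3}$, as a function of $t_*$, to $f$ forwards and to $0$ backwards.

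\emph{Step 3: the far zone.} Put $u=t-r$ and $h=E-p_r$. At fixed $u$ we have $r\partial_rm\to I_0$ as $r\to\infty$, so we can solve for $r=\mathcal R(u,m)$. Let $R(m)$ be the solution for $a=0$. Then $\ln R=(m-p_z)/I_0+o(1)$ and $\mathcal R=R+O(R^{1/2})$, both with all derivatives. Since
\[
m^2=h(2E-h),\qquad E\,dt-p_r\,dr=E\,du-\mathcal R\,dh+d(hr),
\]
$\mathcal R$ is the Hamiltonian of the motion when $h$ is used as time. There is no singularity at the outer turning point $h=E$.

Let $\nu=h/m$. On the domain $R\ge E^{2+\delta/2}$, let $\mathcal S^s$ be the class of functions of $(u,m,\nu)$, periodic in $u$, all of whose derivatives $\partial_u^i\partial_m^j(\nu\partial_\nu)^l$ are $O(R^s)$. In the variables $(E,h)$,
\[
\partial_E=\nu\Big(\partial_m-\frac{\nu\partial_\nu}{m}\Big),\qquad\partial_h=\frac{\nu^{-1}-\nu}2\,\partial_m+\frac{\nu^{-1}+\nu}{2m}\,\nu\partial_\nu .
\]
Also $\nu^{\pm1}\le E$, so $\nu^{-2}\in\mathcal S^{1-\delta'}$ with $\delta'=\delta/(4+\delta)$.

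Suppose that the Hamiltonian is $\mathcal R_0(E,h)+\mathcal R_1$, where $\mathcal R_0-R\in\mathcal S^{1/2}$, $\mathcal R_1\in\mathcal S^s$ with $s\le1/2$, and $\langle\mathcal R_1\rangle=0$. Then $\partial_E\mathcal R_0\asymp\nu R$. Use the generating function $u\hat E+\chi(u,\hat E,h)$, where
\[
\chi_u=-\mathcal R_1/\partial_E\mathcal R_0,\qquad\langle\chi\rangle=0,\qquad\text{so that }\chi\in\nu^{-1}\mathcal S^{s-1}.
\]
It changes $u$, $m$ and $\ln\nu$ by elements of $\mathcal S^{s-1}$, and so preserves the classes. The new perturbation consists of Taylor remainders in $\mathcal S^{2s-1}$ and of $\chi_h\in(1+\nu^{-2})\mathcal S^{s-1}$. It thus lies in $\mathcal S^{s-\delta'}$, and we add its mean to $\mathcal R_0$. Finitely many steps, each shrinking the domain slightly, give coordinates $(\hat u,\hat E)$ with
\[
\hat u-u\in\mathcal S^{-1/2},\qquad\hat E-E\in\nu^{-1}\mathcal S^{-1/2},\qquad\mathcal R_1\in\mathcal S^{-M},
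\]
where $M$ is as large as we wish. On $\{r=r_N\}$, as a function of $(u,E)$, we have $\hat E-E=O_k(N^{-\delta/2})$.

Let $h_+<E<h_-$ be the solutions of $R=r_N$. From $r=r_N$ to the surface $\{h=\hat E\}$, use the variables $\hat u-\int_{h_\pm}^h\partial_E\mathcal R_0\,dh$ and $\hat E$. On each branch $R$ increases towards that surface, so the integral and its derivatives are $O(R^C)$. The vector field and its derivatives are therefore $O(R^{C-M})$. Since $h$ ranges over an interval of length $O(N)$, these variables change by $O_k(N^{-M/2})$.

Let $\mathcal E^\pm(t_*,E_*)$ be the value of $\hat E$ at the next, respectively the previous, crossing of $\{h=\hat E\}$. These functions do not depend on $N$. Taking $C\delta\le1/4$, Steps 1--3 give
\begin{equation}\label{adi}
\partial_{t_*}^i\partial_{E_*}^j(\mathcal E^\pm-E_*)=O(E_*^{-3j/4}),\qquad\mathcal E^+-E_*\to f,\qquad\mathcal E^--E_*\to0,
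\end{equation}
for $i+j\le k+3$, with convergence in $\mathcal C^{k+3}(\TT)$.

\emph{Step 4: the normal form.} The flow carries the curve $\{\mathcal E^\pm=e\}$ onto the circle $\{h=\hat E=e\}$. By invariance of the action integral, $\oint E_*\,dt_*=Te$ on that curve. So the curve is a graph $E_*=e+\partial_{t_*}W^\pm(t_*,e)$, with $W^\pm$ periodic of zero mean. Put $X^\pm=t_*+\partial_eW^\pm$. Both $(X^\pm,\mathcal E^\pm)$ are exact symplectic coordinates on the set of pericentres.

We take $(x,E)=(X^-,\mathcal E^-)$ and $S=(X^+,\mathcal E^+)$. Then (ii) follows from \eqref{adi}. The value of $\mathcal E^-$ at the next pericentre is the value of $\mathcal E^+$ at the present one. By preservation of area, the value of $X^-$ there is $X^++\tau(\mathcal E^+)$ for some function $\tau$. This is (i).

To compute $\tau$, evaluate $\hat u$ on $\{h=\hat E=e\}$ from the two adjacent pericentres. By Step 3 it equals
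\[
X^\pm+\int_{h_\pm}^e\partial_E\mathcal R_0\,dh+\pi^\pm(X^\pm,e),
\]
where $\pi^\pm$ are periodic in $X^\pm$ and their derivatives are $O(N^C)$. Subtract the two expressions and average in $X^+$. This gives $\tau(e)=\int_{h_+}^{h_-}\partial_E\mathcal R_0\,dh+O(N^C)$ in $\mathcal C^k$. Here $\partial_E\mathcal R_0=\nu R'(m)+\nu\mathcal S^{1/2}$ and $m^2=e^2-(h-e)^2$. Laplace's method in the variable $h-e$ yields
\[
\tau^{(j)}(E)\sim I_0^{-j}\sqrt{2\pi E/I_0}\;e^{(E-p_z)/I_0},\qquad0\le j\le k,
\]
which proves (iii).

\emph{Step 5: the section.} The three zones cover the region of high energy, and the estimates hold from any starting point in them. So every point of high energy lies on one of the excursions just described, along which $H$ varies by $O(1)$. Let the cylinder consist of the pericentres with $\mathcal E^-\ge\underline E$. Let $\Sigma_0=\{t=0,\ H\le\underline E+C_1\}$, with $C_1$ large and $\underline E+C_1$ a regular value. A point with $t=0$ outside $\Sigma_0$ lies on an excursion whose ends belong to the cylinder. Hence $\Sigma$ is a global section, and flight times are bounded on bounded sets.

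The return map is a smooth transition map between transversal surfaces, except on orbits through $\partial\Sigma$ or through the intersection of the two pieces. These are compact curves at bounded energy, which gives (iv). The remaining assertions are contained in Steps 1--4.
\end{proof}

\section{Existence and prevalence of oscillatory motions}\label{s5}
Let $F$ be as in Theorem \ref{B}, with $k$ large. Its value is fixed after Lemma \ref{L5}. Let $N$ be a large parameter, and put
\[
\ell=\ln^2N,\qquad\eta=e^{-\ell}.
\]
The constants $c,C>0$ do not depend on $N$. We write $z_j=F^j(z)$, and $z_j=(x_j,E_j)$ on the cylinder. All orbit segments have length at most $N^3$ and lie in $\{E\le N^4\}$.

A set or a number is \emph{negligible} if its area or its modulus is $O(N^{-M})$ for every $M$. The segments that meet a negligible set form a negligible set. We shall use the standard sublevel estimate \cite{CCW}: if $|\theta^{(\nu)}|\ge b>0$ on an interval, then on that interval
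\begin{equation}\label{sub}
|\{|\theta|\le\varepsilon\}|\le C_\nu(\varepsilon/b)^{1/\nu}.
\end{equation}

\subsection{Distortion and random phases}
A point is \emph{low} if $E<\ell^2$, and \emph{high} otherwise. It is \emph{regular} if its distance from $\mathcal Z$ exceeds $\eta$ and, in case $E\ge\ell^2/2$, also $|\kappa_x|\ge\eta$. The function $f'$ has zeros of finite order only. By (ii) and \eqref{sub}, the segments containing an irregular point have area at most $e^{-c\ell}$. We discard them.

Let $w_{j+1}=DF(z_j)w_j\neq0$ and $\lambda_j=|w_j|$. If $E_j\ge\ell^2/2$, then
\begin{equation}\label{V}
c\eta\,\tau'(E_j)\lambda_j\le\max(\lambda_{j-1},\lambda_{j+1})\le C\tau'(E_j)\lambda_j .
\end{equation}
Indeed, write $w_j=(\xi_j,\zeta_j)$. From $\zeta_{j+1}=\kappa_x\xi_j+(1+\kappa_E)\zeta_j$ we get $\max(|\zeta_j|,|\zeta_{j+1}|)\ge c\eta\lambda_j$. Since $DS^{\pm1}$ are bounded,
\[
\lambda_{j+1}\ge\tau'(E_{j+1})|\zeta_{j+1}|-C\lambda_j,\qquad\lambda_{j-1}\ge c\big(\tau'(E_j)|\zeta_j|-\lambda_j\big),
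\]
and \eqref{V} follows.

Call $j$ \emph{expanding} if $E_j\ge\ell^2/2$ and $\lambda_{j+1}\ge\eta^2\tau'(E_j)\lambda_j$. By \eqref{V}, this holds whenever $E_j\ge\ell^2/2$ and $\lambda_j\ge\lambda_{j-1}$. So, along a run of high points, $\ln\lambda_j$ first decreases and then increases. All its steps except at most one have size $\asymp E_j$.

The next formulas hold for any sequence of area- and orientation-preserving maps $F_i$, with $z_{i+1}=F_i(z_i)$. Let $A_i=DF_i(z_i)$, $w_{i+1}=A_iw_i$ and $A_{i,j}=A_{j-1}\cdots A_i$. Let $\delta_i\ge1$ bound the derivatives of $F_i$ of orders $1,\dots,k$ on the disc of radius $\eta$ about $z_i$. For $F_i=F$ and large $E_i$ we take $\delta_i=C\tau'(E_i)$.

Let $J$ be the rotation by $\pi/2$. If $y_{i+1}=A_iy_i$ and $\det(w_i,y_i)=1$, then
\begin{equation}\label{tel}
y_i=m_iw_i+\frac{Jw_i}{\lambda_i^2},\qquad m_{i+1}-m_i=t_i:=\frac{\langle A_iJw_i,A_iw_i\rangle}{|w_i|^2|A_iw_i|^2}.
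\end{equation}
We have $|t_i|\le\delta_i/\lambda_i\lambda_{i+1}$, and this bound is at least $\max(\lambda_i^{-2},\lambda_{i+1}^{-2})$. Hence
\begin{equation}\label{norm}
\|A_{i,j}\|\le3\lambda_i\lambda_j\sum_{i\le l<j}\frac{\delta_l}{\lambda_l\lambda_{l+1}}\qquad(i<j).
\end{equation}
Define
\[
\Xi_n=\sum_{0\le i<n}\delta_i\lambda_i^2\lambda_{i+1}\Big(\frac1{\lambda_{i+1}^2}+\sum_{i<l<n}\frac{\delta_l}{\lambda_l\lambda_{l+1}}\Big).
\]
Then $\Xi_n\ge\lambda_i$ for $i<n$. The $i$-th summand is at most
\begin{equation}\label{summ}
n(\max_l\delta_l)^3\lambda_i^3\max_{i\le l\le n}\lambda_l^{-2}\ \text{ in general},\qquad C\eta^{-4}\lambda_i\ \text{ if $i,\dots,n-1$ are expanding.}
\end{equation}

\begin{Lem}\label{L1}
Let $z_j(\sigma)$ be the orbit of $z_0+\sigma w_0$, and let $t_i(\sigma)$ be given by \eqref{tel} with $w_i(\sigma)=z_i'(\sigma)$. For $|\sigma|\le c\eta/\Xi_n$, $j\le n$, $i<n$ and $0\le\nu<k$,
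\[
|z_j^{(\nu+1)}(\sigma)|\le C\lambda_j\Xi_n^{\nu},\qquad|t_i^{(\nu)}(\sigma)|\le C\,\frac{\delta_i\,\Xi_n^\nu}{\lambda_i\lambda_{i+1}} .
\]
\end{Lem}
\begin{proof}
Put $Y_i=z_i(\sigma)-z_i$ and $\mathcal N_i(Y)=F_i(z_i+Y)-z_{i+1}-A_iY$. Then
\[
Y_j=\sigma w_j+\sum_{i<j}A_{i+1,j}\,\mathcal N_i(Y_i),\qquad\sum_{i<j}\|A_{i+1,j}\|\delta_i\lambda_i^2\le3\Xi_n\lambda_j,
\]
the inequality by \eqref{norm}. Since $|D\mathcal N_i(Y)|\le\delta_i|Y|$, induction on $j$ gives $|Y_j'-w_j|\le12\,\Xi_n|\sigma|\lambda_j\le\lambda_j/2$. In particular $|Y_i|<\eta$ for $i<n$.

Now differentiate $\nu+1\ge2$ times. The terms $D\mathcal N_i(Y_i)Y_i^{(\nu+1)}$ contribute at most $6\,\Xi_n|\sigma|\lambda_j\max_i|Y_i^{(\nu+1)}|/\lambda_i$, and are absorbed. By induction on $\nu$, and since $\lambda_i\le\Xi_n$, the other terms in the derivative of $\mathcal N_i(Y_i)$ are at most $C\delta_i\lambda_i^2\Xi_n^{\nu-1}$. This proves the first bound. The second follows from it and \eqref{tel}.
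\end{proof}

By Fubini's theorem there is a unit vector $e$ such that, outside a set of area $e^{-c\ell}$, we have $|DF^je|\ge\eta\|DF^j\|\ge\eta$ for all $j\le N^3$. Take $w_0=e$. We call $j\ge1$ \emph{fresh} if the segment lies outside the sets excluded so far, $j-1$ is expanding, and $\Xi_j\le\eta^{-5}\lambda_{j-1}$.

Outside the excluded sets, $j$ is fresh whenever $E_0,\dots,E_{j-1}\ge\ell^2/2$. Indeed, $0$ is then expanding by the choice of $e$, so are $1,\dots,j-1$, and \eqref{summ} applies.

\begin{Lem}\label{L2}
Let $\Phi(z_0,\dots,z_{j-1};x)$ be bounded by $1$, $\eta^{-1}$-Lipschitz in each $z_i$, of zero mean in $x$, and zero for $E_0>N^4$. Then
\[
\Big|\int\Phi(z_0,\dots,z_{j-1};x_j)\,d\mu\Big|\le e^{-c\ell}+\mu\{\Phi\ne0,\ j\text{ is not fresh}\}.
\]
\end{Lem}
\begin{proof}
Cut the cylinder along $x=0$, discard the points within $\eta$ of the cut, and foliate $\Sigma$ by lines parallel to $e$. To each point for which $j$ is fresh, assign the dyadic interval of its line that contains it and has length between $\eta^{10}/2\lambda_{j-1}$ and $\eta^{10}/\lambda_{j-1}$.

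On this interval, by Lemma \ref{L1}, the points $z_0,\dots,z_{j-1}$ move by $O(\eta^5)$. Since $\zeta_j=O(\lambda_{j-1})$, we also have $x_j'=\pm\lambda_j(1+O(\eta^5))$. So $x_j$ turns at least $c\eta^{12}\tau'(E_{j-1})\ge\eta^{-1}$ times, at nearly constant speed. The mean of $\Phi$ over the interval is therefore $O(\eta)$. The maximal assigned intervals are disjoint and cover the fresh points. Integrating over the lines gives the result.
\end{proof}

At large energy, $E_j=E_{j-1}+\kappa(z_{j-1})$ is a Lipschitz function of $z_{j-1}$. So $\Phi$ may also depend on $E_j$.

Put $Q\psi(E)=\langle\psi(E+\kappa(\cdot,E))\rangle$ and $\Lambda(E)=\langle\kappa^2\rangle$, so that $\Lambda\to\langle f^2\rangle>0$. Exactness of $S$ gives $\langle\kappa(1+\alpha_x)\rangle=0$, and $\det DS=1$ gives $\alpha_x=-\kappa_E+O(E^{-3/2})$. Thus $\langle\kappa\rangle=\Lambda'/2+O(E^{-3/2})$. By Taylor's formula,
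\begin{equation}\label{gen}
\psi'=\chi/\Lambda,\quad\chi^{(j)}=O(E^{-j})\ \ (j\le2)\qquad\Longrightarrow\qquad Q\psi-\psi=\tfrac12\chi'+O(E^{-3/2}).
\end{equation}

\begin{Lem}\label{L3}
Fix $\varepsilon,C_0>0$. Let $N/3\le K\le N^{1.1}$, $U=\{|E-K|\le C_0\}$ and $1\le n\le K^{2-\varepsilon}$. Then the points of $U$ with $|E_j-K|>K/2$ for some $j\le n$ form a negligible set. Moreover
\[
\int_U|E_n-E_0|\,d\mu\le C\sqrt n,\qquad\sum_{j<n}\mu(U\cap F^{-j}U)\le C\sqrt n .
\]
\end{Lem}
\begin{proof}
Let $\psi'=1/\Lambda$. Take a Lipschitz cutoff $\chi_0(E_0)$ equal to $1$ on $U$ and supported in a slightly wider layer. Take another one, $\chi_1$, equal to $1$ on $[K/2,3K/2]$ and supported in $[K/3,2K]$. Put
\[
\Delta_j=\big(\psi(E_{j+1})-Q\psi(E_j)\big)\prod_{i\le j}\chi_1(E_i),\qquad S_n=\sum_{j<n}\Delta_j .
\]
The $\Delta_j$ are bounded and have zero mean in $x_j$. By Lemma \ref{L2}, applied after division by a power of $N$, the integral $\int\chi_0S_j^{2b-1}\Delta_j$ is negligible for each fixed $b\in\mathbb N$. Expanding $S_{j+1}^{2b}$ and arguing by induction on $b$, we get $\int\chi_0S_n^{2b}\le C_bn^b$.

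Until $E_j$ leaves $[K/2,3K/2]$, \eqref{gen} gives $\psi(E_j)-\psi(E_0)=S_j+O(jK^{-3/2})$. The first claim follows from Markov's inequality with $b$ large, and the second from the case $b=1$.

For the third, let $V=(1+(\psi-\psi(K))^2)^{1/2}$. Convexity and \eqref{gen} give $QV-V\ge c\mathbf 1_U-CK^{-3/2}$ on $[K/3,2K]$. By Lemma \ref{L2} and the first claim, $\int\chi_0(V(E_{j+1})-QV(E_j))$ is negligible. Summing over $j<n$, we get
\[
c\sum_{j<n}\mu(U\cap F^{-j}U)\le\int\chi_0V(E_n)+CnK^{-3/2}\le C\sqrt n .\qedhere
\]
\end{proof}

\begin{Lem}\label{L4}
Let $\mathcal U\subset\TT^2$ be a fixed closed set of normalized area less than $10^{-200}$, and let $n=\lceil\ell^{3/4}\rceil$. For all high points $z_0$ outside a negligible set, at most $n/100$ of the pairs $(x_i,x_{i+1})$, $1\le i\le n$, belong to $\mathcal U$.
\end{Lem}
\begin{proof}
Choose a Lipschitz function $\varphi$ with $\mathbf 1_{\mathcal U}\le\varphi\le1$ and mean less than $10^{-200}$. If the conclusion fails, there is a set $\mathcal I$ of at least $n/200$ indices, no two consecutive, with $\prod_{i\in\mathcal I}\varphi(x_i,x_{i+1})=1$.

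Insert a cutoff supported in $E_0\ge\ell^2-1$. Then $E_i\ge\ell^2/2$ for $i\le n+1$. Lemma \ref{L2} lets us integrate out the phases one at a time, starting with the last. The integral of the product is thus at most $CN^410^{-n}+Cne^{-c\ell}$. There are at most $2^n$ sets $\mathcal I$, and $\ln N\ll n\ll\ell$.
\end{proof}

\subsection{Cancellations are short}
Let $g=1/f'$, and let $\mathcal C\neq\emptyset$ be the finite set of critical points of $f$. The next lemma will show that the future of an orbit cannot mirror its past closely enough to cancel it.

\begin{Lem}\label{L5}
There is a closed null set $Z\subset\TT^2$, containing $\mathcal C\times\TT$, with the following property. For every neighbourhood $\mathcal U$ of $Z$ and every compact $\mathcal K\subset\TT\setminus\mathcal C$, there are $k_1$ and $\varepsilon_1>0$ such that:
\begin{itemize}
\item[(a)] $\max_{20\le\nu\le k_1}|g^{(\nu)}(x)|>\varepsilon_1$ for all $x\in\mathcal K$;
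\item[(b)] there are no $x_i,y_i\in\mathcal K$, $\rho_i\ne0$, $\omega_i>0$ $(1\le i\le5)$ such that $(x_i,x_{i+1})\notin\mathcal U$ for $i\le4$,
\begin{equation}\label{match}
|g^{(\nu)}(x_i)+\rho_i^{\nu-2}g^{(\nu)}(y_i)|\le\varepsilon_1\max(1,|\rho_i|)^{\nu-2}\qquad(20\le\nu\le k_1),
\end{equation}
and, for $i\le4$ and with relative errors at most $\varepsilon_1$,
\begin{equation}\label{rec}
\rho_{i+1}=\rho_i\,\omega_i\frac{f'(y_i)}{f'(x_i)},\qquad\omega_{i+1}=\omega_i\,e^{-c_0(f(x_{i+1})+f(y_{i+1}))}.
\end{equation}
\end{itemize}
\end{Lem}
\begin{proof}
Consider the isometries $\varsigma(x)=\pm x+\text{const}$ of $\TT$ for which $g+g\circ\varsigma$ is constant. They permute $\mathcal C$, so there are finitely many. For each of them put
\[
\varphi_\varsigma=|f'/f'\circ\varsigma|,\qquad\psi_\varsigma=\varphi_\varsigma\,e^{c_0(f+f\circ\varsigma)}.
\]
Let $Z$ be the union of $\mathcal C\times\TT$, $\TT\times\mathcal C$, and the sets $\{\varphi_\varsigma(x)=\psi_{\tilde\varsigma}(x')\}$ for which $\varphi_\varsigma$ and $\psi_{\tilde\varsigma}$ are not both constant. It is closed, and it is null by analyticity.

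Part (a) follows by compactness, since $g$ is not a polynomial. Suppose that (b) fails for all $k_1$ and $\varepsilon_1$. By (a) and \eqref{match}, the $\rho_i$ stay away from $0$ and $\infty$. By \eqref{rec}, so do the $\omega_i$. In the limit we obtain a configuration with $(x_i,x_{i+1})\notin Z$, for which \eqref{rec} is exact and
\[
s\mapsto g(x_i+s)+\rho_i^{-2}g(y_i+\rho_is)
\]
is a polynomial. This polynomial is bounded on an unbounded set, namely where both arguments keep a small fixed distance from $\mathcal C$. So it is constant. Comparing minimal periods gives $\rho_i=\pm1$. Hence $y_i=\varsigma_i(x_i)$ for one of the isometries above, with slope $\rho_i$.

Now \eqref{rec} gives $\omega_i=\varphi_{\varsigma_i}(x_i)$ for $i\le4$, and $\varphi_{\varsigma_i}(x_i)=\psi_{\varsigma_{i+1}}(x_{i+1})$ for $i\le3$. By the definition of $Z$, both $\varphi_{\varsigma_i}$ and $\psi_{\varsigma_i}$ are constant for $i=2,3$. Then $f'\circ\varsigma_i$ is a constant multiple of $f'$. As $g+g\circ\varsigma_i$ is constant, $f'\circ\varsigma_i=-f'$. Also $f+f\circ\varsigma_i$ is constant, so $f'+\rho_if'\circ\varsigma_i=0$. Therefore $\rho_2=\rho_3=1$. But \eqref{rec} gives $\rho_3=-\omega_2\rho_2<0$, a contradiction.
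\end{proof}

Fix a closed neighbourhood $\mathcal U$ of $Z$ to which Lemma \ref{L4} applies. Fix a compact $\mathcal K\subset\TT\setminus\mathcal C$ containing a uniform neighbourhood of every $x$ such that $(x,x')\notin\mathcal U$ for some $x'$. Take $k\ge k_1+2$, and $k$ larger than the order of every zero of $f'$ plus one.

\begin{Pro}\label{P3}
Let $\beta=\log_27<2.81$. For all orbit segments outside a negligible set the following holds. Let $v_{j+1}=DF(z_j)v_j\ne0$ and $b_j=\ln|v_j|$. If $p<q$, and $B$ is the number of low points $z_j$ with $p<j<q$, then
\[
\max_{p\le j\le q}b_j-\max(b_p,b_q)\le\ell^8B^\beta .
\]
\end{Pro}
\begin{proof}
We discard the segments that meet the exceptional set of Lemma \ref{L4}, and those that meet a negligible set $\mathcal X$ defined in Step 4. Suppose that the inequality fails for some $v$, and choose $[p,q]$ with $B$ minimal. Let the maximum be attained at time $t$. By \eqref{V}, $z_t$ is low, so $B\ge1$.

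Put $R=\ell^8B^\beta$ and normalize $b_t=R$. Shrinking the interval, we may assume $b_p,b_q<0\le b_j$ for $p<j<q$. By minimality this does not change $B$. We describe the side $j\ge t$; the other side is symmetric.

\emph{Step 1: the shape of a minimal counterexample.} Let $d_j=\min_{[t,j]}b$ and $d_*=\ell^4\sqrt R$. We claim that, for $t\le j<q$,
\begin{equation}\label{shape}
z_j\text{ low}\ \Longrightarrow\ d_j\ge d_*,\qquad\qquad b_j\le\tfrac76d_j .
\end{equation}
Let the minimum $d_j$ be attained at $j'\in[t,j]$. If $z_j$ is low, then $(p,j')$ contains at most $B-1$ low times. Minimality gives $R-d_j\le\ell^8(B-1)^\beta$, whence $d_j\ge\ell^8B^{\beta-1}\ge d_*$.

For the second claim, suppose that $s=b_j-d_j>0$, so that $j'>t$. Let $B'$ be the number of low times in $(j',q)$. Then $1\le B'\le B-1$, by \eqref{V} and because $t$ is low. Minimality, applied to $[j',q]$ and to $[p,j']$, gives
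\[
s\le\ell^8B'^\beta,\qquad s\le R-d_j\le\ell^8(B-B')^\beta .
\]
Let $B''=\min(B',B-B')$. By convexity,
\[
d_j\ge\ell^8\big(B^\beta-(B-B')^\beta\big)\ge(2^\beta-1)\,\ell^8B''^\beta\ge6s .
\]
This proves \eqref{shape}.

Next, $E_j\le C\sqrt R$ on $[p,q]$. Indeed, suppose that the maximal energy $K$ exceeds $\sqrt R\ge\ell^4$. Since $z_t$ is low, there are $cK$ consecutive interior times with energy in $[K/4,K/2]$. On them $b$ oscillates by at least $cK^2$, by \eqref{V}. So $cK^2\le R$.

Consequently $q-p$ and all the $\delta_j$ are at most $G=e^{C\sqrt R}$, and $\ln G=o(d_*)$. We call the times with $d_j<d_*$ the \emph{final stretch}. Before $q$ they are all high, by \eqref{shape}. On the final stretch $b_j=d_j$ is decreasing, because by \eqref{V} an increase would continue until $q$.

\emph{Step 2: a transversal line.} Let $w_t$ be a coordinate unit vector at an angle at least $\pi/4$ from the line of $v_t$. Apply Lemma \ref{L1} to the line $z_t+\sigma w_t$, starting from time $t$.

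On the side $j\le t$ we iterate $F^{-1}$, and replace the points of the final stretch by their images under $S$. The maps there become $\mathcal T^{-1}\circ S^{-1}$. This has the same form as $F$, with $-\tau$ and $-f$ in place of $\tau$ and $f$. Quantities on that side carry a bar.

The determinant of $w_j$ and $v_j$ is constant, and \eqref{norm} can be applied to $v$. Together these give
\begin{equation}\label{two}
ce^{R-b_j}\le\lambda_j\le G^Ce^{R+b_j-2d_j}.
\end{equation}
By \eqref{shape}, $G^{-C}e^{R-7d_j/6}\le\lambda_j\le G^Ce^{R-5d_j/6}$. Since $d_j$ is non-increasing, \eqref{summ} shows that the $i$-th summand of any $\Xi_n$ is at most $G^Ce^{R-d_i/6}$. Thus $\Xi_{i+1}\le G^Ce^{R-d_i/6}$, and Lemma \ref{L1} gives, for $20\le\nu<k$,
\begin{equation}\label{loop}
|t_i^{(\nu)}|\le G^Ce^{(\nu-2)R-(\nu-14)d_i/6}\le G^Ce^{(\nu-2)(R-d_*/180)}\qquad\text{if }d_i\ge d_*/10 .
\end{equation}

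By \eqref{two}, $\lambda_i$ is larger when $d_i<0.9\,d_*$ than at the start of the final stretch. So all such $i<q$ are expanding for $w$. The summands of $\Xi$ with $d_i\ge0.9\,d_*$ add up to at most $G^Ce^{R-0.15d_*}$, and the others obey the second bound in \eqref{summ}. Therefore
\begin{equation}\label{clean}
\Xi_{i+1}\le\eta^{-5}\lambda_i,\qquad|t_i^{(\nu)}|\le\eta^{-C}\lambda_i^{\nu-2}\quad(0\le\nu<k)\qquad\text{if }d_i<d_*/10 .
\end{equation}
The bounds \eqref{loop} and \eqref{clean} hold for $|\sigma|\le c\eta/\Xi_{i+1}$.

\emph{Step 3: the last term.} We shall work in the range
\begin{equation}\label{range}
R-d_*/200\le\ln\lambda_i\le R-d_*/400 .
\end{equation}
By \eqref{two}, it contains at least $c\ell^4$ consecutive indices on each side, all with $d_i<d_*/100$. Let $i$ be one of them, with $x_i\in\mathcal K$. Use the variable $s=\xi_i\sigma$, where $\xi_i$ is the $x$-component of $w_i$. By Lemma \ref{L1} and \eqref{clean}, the jet of $z_i(\sigma)$ at $s=0$ differs from that of $z_i+(s,0)$ by $O(\eta^{-C}\lambda_{i-1}/\lambda_i)=o(1)$. Moreover, with derivatives,
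\[
\frac{DF}{\tau'(E+\kappa)}=\begin{pmatrix}\kappa_x&1+\kappa_E\\0&0\end{pmatrix}+O(1/\tau').
\]
Substituting in \eqref{tel} and using (ii), we find that as $N\to\infty$
\begin{equation}\label{last}
t_i^{(\nu)}(0)=\xi_i^{\nu-2}\big(g^{(\nu)}(x_i)+o(1)\big),\qquad\xi_{i+1}=\tau'(E_{i+1})f'(x_i)\,\xi_i\,(1+o(1)).
\end{equation}
On the other side, the first formula holds with $-g$ in place of $g$. The second is unchanged, since both $\tau'$ and $f'$ change sign. The energy changes there by $-f(\bar x_i)+o(1)$.

\emph{Step 4: comparison of the two sides.} On each side, consecutive values of $\ln\lambda_i$ near the range \eqref{range} differ by at least $c\ell^2$. Group two values, necessarily from opposite sides, if they differ by at most $\ell^{3/2}$. This produces \emph{clusters} of one or two elements, separated by gaps larger than $\ell^{3/2}$.

Fix a cluster in the range \eqref{range}, and let $\lambda$ be its largest $\lambda_i$. Put
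\[
\theta(\sigma)=\sum t_i(\sigma)-\sum\bar t_i(\sigma),
\]
where each sum runs from time $t$ up to and including the cluster.

Apply \eqref{tel} to $y=v/\det(w,v)$. The value $m_t$ is the same for both sides. Also $|m_q|\le|y_q|/\lambda_q\le Ce^{-2R}$, and likewise at $p$. Hence $\theta(0)$ is, up to $O(e^{-2R})$, a signed sum of the omitted terms $t_i(0)$ and $\bar t_i(0)$. By \eqref{clean},
\begin{equation}\label{small}
|\theta(0)|\le e^{-\ell^{3/2}}\lambda^{-2}.
\end{equation}
By \eqref{loop} and \eqref{clean}, for $20\le\nu<k$ and $|\sigma|\le\eta^{7}/\lambda$ we have $|\theta^{(\nu)}|\le\eta^{-C}\lambda^{\nu-2}$. The terms before the cluster contribute only $o(\lambda^{\nu-2})$ to this derivative.

Suppose that $|\theta^{(\nu)}(0)|\ge\eta\lambda^{\nu-2}$ for some $20\le\nu\le k_1$. Then, for a suitable constant $C_2$,
\begin{equation}\label{big}
|\theta^{(\nu)}(\sigma)|\ge\tfrac12\eta\lambda^{\nu-2}\qquad\text{for }|\sigma|\le\eta^{C_2}/\lambda .
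\end{equation}
We show that this happens only on a negligible set. By \eqref{tel}, $\theta$ is the restriction to our line of the function
\[
\mathfrak m(F^{j})-\mathfrak m(S\circ F^{-\bar\jmath}),\qquad\mathfrak m(\mathcal G)=\frac{\langle D\mathcal G\,Jw_t,D\mathcal G\,w_t\rangle}{|D\mathcal G\,w_t|^2},
\]
for some $j,\bar\jmath\le N^3$. This function does not otherwise depend on $v$.

Let $\mathcal X$ be the set of low regular points at which \eqref{small} and \eqref{big} hold for some choice of $w_t,j,\bar\jmath,\nu$ and $1\le\lambda\le e^{N^9}$. Fix these data, with $\lambda$ fixed up to a factor $2$; there are at most $N^C$ choices. Divide the lines parallel to $w_t$ into intervals of length $\eta^{C_2}/2\lambda$. By \eqref{sub}, the corresponding points of $\mathcal X$ occupy in each interval a length at most $C(e^{-\ell^{3/2}}/\eta)^{1/\nu}/\lambda$. This is less than a fraction $\eta$ of the interval. So $\mathcal X$ is negligible, and we have discarded it. Therefore
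\begin{equation}\label{flat}
|\theta^{(\nu)}(0)|<\eta\lambda^{\nu-2}\qquad(20\le\nu\le k_1)
\end{equation}
for every cluster in the range \eqref{range}.

By Lemma \ref{L4}, on each side at most $2\%$ of the indices in that range have $(x_i,x_{i+1})\in\mathcal U$, in the original coordinates and order of time. So there are five consecutive clusters containing no such index. All their phases lie in $\mathcal K$.

By \eqref{last}, \eqref{flat} and Lemma \ref{L5}(a), none of these clusters is a singleton. Hence they are five pairs, with consecutive indices on both sides. Number them $1,\dots,5$, and put
\[
y_i=\bar x_i,\qquad\rho_i=\bar\xi_i/\xi_i,\qquad\omega_i=\tau'(\bar E_{i+1})/\tau'(E_{i+1}).
\]
For large $N$, \eqref{last} and \eqref{flat} give \eqref{match}, while \eqref{last} and (iii) give \eqref{rec}. This contradicts Lemma \ref{L5}(b).
\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}
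Fix a smooth $\varrho\ge0$, supported in $(1,2)$ and equal to $1$ on $[4/3,5/3]$. Put $\varrho_N=N^{-1}\varrho(E/N)$.

\begin{Pro}\label{P4}
There is $C$ such that, for every measurable invariant set $\Gamma$ and all large $N$,
\[
\Big|\int_\Gamma(\varrho_N-\varrho_{2N})\,d\mu\Big|\le CN^{-1/400}.
\]
\end{Pro}
\begin{proof}
Let $\chi$ be the function supported in $(1,4)$ with $\chi'(s)=\varrho(s)-\frac12\varrho(s/2)$. Let $\Psi'=2\chi(E/N)/\Lambda$, with $\Psi=0$ for $E\ge4N$, and extend $\Psi$ as a constant to all of $\{E\le N\}$. Then $\Psi$ is integrable and $|\Psi|\le CN$. By \eqref{gen},
\[
u:=Q\Psi-\Psi=\varrho_N-\varrho_{2N}+O(N^{-3/2}).
\]
The function $\Delta=\Psi\circ F-\Psi-u$ is bounded and has zero mean in $x$. Both $u$ and $\Delta$ are supported in $\{N-C\le E\le4N+C\}$. Since $\Gamma$ is invariant, $\int_\Gamma u=-\int_\Gamma\Delta$. So it suffices to prove that
\begin{equation}\label{goal}
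\frac1n\int\Big|\sum_{j<n}\Delta(z_j)\Big|\,d\mu\le CN^{-1/400},\qquad n=\lfloor N^{2.02}\rfloor .
\end{equation}

Put $K=N^{1.015}$ and $M=N^{1.03}$. By Lemma \ref{L3}, the points with $E_0>K$ give a negligible contribution, since they would need more than $n$ steps to reach the support of $\Delta$.

Let $\omega(E)\in[0,1]$ be a Lipschitz cutoff, equal to $1$ on low points and to $0$ for $E\ge\ell^2+1$. The set where $\sum_{j<n}\omega(E_j)>M$ has area at most $Cn\ell^2/M$. On it,
\[
\Big|\sum_{j<n}\Delta(z_j)\Big|\le2\sup|\Psi|+n\sup|u|\le Cn/N .
\]
Its contribution to \eqref{goal} is at most $Cn\ell^2/MN\le C\ell^2N^{-0.01}$.

On the remaining set, $\Delta(z_j)$ equals
\[
\Delta_j=\vartheta\Big(M^{-1}\sum_{i<j}\omega(E_i)\Big)\Delta(z_j),
\]
where $\vartheta$ is a Lipschitz cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We claim that, outside a negligible set of points with $E_0\le2K$, every $j\ge1$ with $\Delta_j\ne0$ is fresh.

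This is already known if $z_0,\dots,z_{j-1}$ are high. In any case at most $2M$ of them are low. For $w_0=e$ we have $\lambda_0=1$ and $\lambda_l\ge\eta$. Hence Proposition \ref{P3}, applied on $[0,l]$, gives
\begin{equation}\label{draw}
\ln\lambda_i-\ln\lambda_l\le\ell^8(2M)^\beta+\ell\le N^{2.9}\qquad(i\le l\le j).
\end{equation}
If there is a low point, the last run of high points climbs from $\ell^2+O(1)$ to $E_j\ge N-C$. By Lemma \ref{L3}, applied at height $N/3$, it contains $cN^{1.99}$ points of energy at least $N/6$. By \eqref{V} and \eqref{draw}, at most $CN^{1.9}$ of them belong to its decreasing part. So the run ends with expanding indices $j_*,\dots,j-1$, and
\[
\ln\lambda_{j-1}-\ln\lambda_{j_*}\ge cN^{2.99}.
\]
All the $\delta_i$ are at most $e^{Cn}$. By \eqref{summ} and \eqref{draw}, the summands of $\Xi_j$ with $i<j_*$ add up to at most $e^{CN^{2.9}}\lambda_{j_*}\le\lambda_{j-1}$. The others add up to at most $C\eta^{-4}\lambda_{j-1}$. This proves the claim.

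Let $\chi_0(E_0)$ be a Lipschitz cutoff equal to $1$ on $\{E\le K\}$ and supported in $\{E\le2K\}$. By the claim and Lemma \ref{L2}, $\int\chi_0\Delta_i\Delta_j$ is negligible for $i<j$. Also $\int\Delta_j^2\le CN$. By the Cauchy--Schwarz inequality, the remaining contribution to \eqref{goal} is at most
\[
\frac Cn\,(K\cdot nN)^{1/2}\le CN^{-1/400}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Gamma$ be the invariant set of orbits contained in $\{E\le K\}$. Then $\int_\Gamma\varrho_{2^jN}=0$ for large $j$. Summing Proposition \ref{P4} over the scales $2^jN$ gives $\int_\Gamma\varrho_N\le CN^{-1/400}$, with $C$ independent of $K$. Letting $K\to\infty$ and summing over smaller scales, we get
\[
\mu(\mathcal B\cap\{E\le2N\})\le CN^{1-1/400}.
\]
Now let $U=\{|E-N|\le1\}$, $n=\lfloor N^{2-1/400}\rfloor$ and $\Pi=n^{-1}\sum_{j<n}\mathbf 1_{F^jU}$. By Lemma \ref{L3}, $\int_{E>2N}\Pi$ is negligible and $\int\Pi^2\le Cn^{-1/2}$. Since $\mathcal B$ is invariant,
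\[
\mu(\mathcal B\cap U)=\int_{\mathcal B}\Pi\le CN^{1/2-1/800}\,n^{-1/4}\le CN^{-1/1600}.
\]

Finally, let $W$ be a bounded wandering set. Bounded sets have finite area, so $E_j\to\infty$ for almost every point of $W$. Fix $n$, and let $\psi_N=\min(1,(E/N-1)_+)$. For large $N$,
\[
\sum_{j\ge0}\big(\psi_N(E_{j+n})-\psi_N(E_j)\big)=n\qquad\text{almost everywhere on }W.
\]
The sets $F^jW$ are disjoint. Applying Lemma \ref{L3} on $O(N)$ layers, we obtain
\[
n\,\mu(W)\le\int|\psi_N\circ F^n-\psi_N|\,d\mu\le C\sqrt n ,
\]
with $C$ independent of $n$. Hence $\mu(W)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $k$ from Theorem \ref{B} and $F$ from Proposition \ref{P2}. As $F$ has no wandering set of positive measure, almost every orbit is recurrent in both directions of time. The set $\{\sup_{j\ge0}E_j\le K\}$ is forward invariant and has finite area, so it is invariant mod $0$. The same holds backwards. Thus almost every orbit outside $\mathcal B$ is unbounded in both directions. By Proposition \ref{P2}, the corresponding solution is oscillatory, while the orbits in $\mathcal B$ give confined solutions.

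The flow preserves $dr\,dp_r$, and $H$ varies by $O(1)$ during a period. The volume of a union of flights is the integral of the flight time with respect to $\mu$. Hence the numerator in Theorem \ref{A} is at most
\[
C+C\sum_{C\le j\le N+C}\tau(j)\,\mu(\mathcal B\cap\{|E-j|\le1\})\le CN^{-1/1600}\tau(N),
\]
because $\tau$ grows exponentially. For the same reason the denominator is at least $c\,\tau(N)$.
\end{proof}

\section{Conclusions}
Among real-analytic periodic currents with non-zero mean, only the constant ones confine all relativistic particles with non-zero angular momentum. For any other, each passage near the wire transfers an energy that does not vanish as the energy grows. Most particles then move arbitrarily far from the wire and come back, infinitely many times. Confined motions, such as the radially periodic ones of \cite{GT}, occupy a vanishing proportion of the phase space. By Theorem \ref{B}, this does not depend on what happens at bounded energy.

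Three questions remain open. We do not know whether the confined set has finite measure for the return map, nor whether the oscillatory motions contain an ergodic component of density one. Our reduction also does not cover the Newton--Lorentz equation of \cite{GM}, in which a particle can overtake the wave emitted by the wire.

\end{document}
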